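\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\DD}{\mathsf{D}}
\newcommand{\Db}{\DD^{\mathsf{b}}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\Thick}{\mathsf{Thick}}
\newcommand{\stmod}{\mathsf{stmod}}
\newcommand{\StMod}{\mathsf{StMod}}
\newcommand{\add}{\mathsf{add}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cone}{cone}
\newcommand{\kos}{/\!\!/}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
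\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Thick and localising subcategories, and the nucleus of a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite group $G$ and an algebraically closed field $k$ of
characteristic $p$. Tensor ideals in the stable module category of $kG$
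are classified by subsets of the cohomology variety. We determine where a
classification survives without the tensor condition. At a point outside
the nucleus, the localising subcategories form a finite Boolean lattice,
which we describe. At every point of the nucleus, they form a proper class.

We prove the conjecture of Benson, Carlson and Rickard that each non-empty
closed subset of the nucleus supports infinitely many thick subcategories
of finite dimensional modules. We also answer a question of Gratz and
Stevenson: the lattice of thick subcategories of $\stmod(kG)$ is
distributive if and only if all elements of order $p$ have $p$-nilpotent
centralisers.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a finite group and $k$ is an algebraically closed field
of characteristic $p$. Our subject is the classification of the localising
subcategories of the stable module category $\StMod(kG)$, and of the thick
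subcategories of its finite dimensional part $\stmod(kG)$.

For tensor ideals the answer is known. They are classified by their
supports in the variety $V_G=\mathsf{Proj}\,H^*(G,k)$, by work of Benson,
Carlson and Rickard~\cite{BCRi} in the thick case, and of Benson, Iyengar
and Krause~\cite{BIK3} in the localising case. For a $p$-group this is the
whole story. For other groups it misses the subcategories most closely tied
to group cohomology, such as those formed by the modules with no cohomology
and the modules with finitely generated cohomology, which are studied by
Benson and Greenlees~\cite{BG}.

The difficulty is concentrated on the \emph{nucleus} $\Theta_G\subseteq V_G$
of \cite{Be1,BCRo}. This is the union of the images of the maps
$V_E\to V_G$, for those elementary abelian $p$-subgroups $E$ whose
centraliser is not $p$-nilpotent. Since we work projectively, it is empty
exactly when all elements of order $p$ have $p$-nilpotent centralisers.
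That is the hypothesis under which the generation conjectures of~\cite{BG}
are proved there, and under which the thick subcategories for the principal
block $B_0(kG)$ are classified in~\cite{BCRi}. On the basis of examples,
the latter paper predicts the following. The support of a subcategory means
the union of the supports of its objects.

\begin{conjecture}[Benson, Carlson, Rickard]\label{conj:BCR}
Every non-empty closed subset of $\Theta_G$ is the support of infinitely
many thick subcategories of $\stmod(B_0(kG))$.
\end{conjecture}

We prove this, with the largest number of subcategories that cardinality
allows.

\begin{theorem}\label{th:thick}
Let $\fp\in\Theta_G$. There is a family of $|k|$ finite dimensional modules
in the principal block, each having the closure of $\fp$ as its support,
with the following property. No member lies in the thick subcategory
generated by the other members and the finite dimensional modules whose
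support does not contain $\fp$.

Consequently, every non-empty closed subset of $\Theta_G$ is the support of
exactly $2^{|k|}$ thick subcategories of $\stmod(B_0(kG))$, and
Conjecture~\ref{conj:BCR} is true.
\end{theorem}

Next we turn to localising subcategories. Write $\cT(\fp)$ for the
subcategory of $\StMod(kG)$ consisting of the modules supported in
$\{\fp\}$. By the local-global principle, a localising subcategory of
$\StMod(kG)$ amounts to a choice of one in each $\cT(\fp)$. We call a
non-zero localising subcategory \emph{minimal} if it properly contains no
other non-zero one.

\begin{theorem}\label{th:localising}
Let $\fp\in V_G$, and let $E$ be an elementary abelian $p$-subgroup which is
minimal subject to $\fp$ being in the image of $V_E$.
\begin{enumerate}
\item If $\fp\notin\Theta_G$, then $\cT(\fp)$ is a direct product of finitely
many minimal localising subcategories. They are indexed by the
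$N_G(E)$-orbits of pairs $(\fq,S)$, where $\fq\in V_E$ lies over $\fp$ and
$S$ is a simple $kO_{p'}(C_G(E))$-module.
\item If $\fp\in\Theta_G$, then $\cT(\fp)$ has a proper class of localising
subcategories, each generated by one module in the principal block.
\end{enumerate}
\end{theorem}

So at a point of the nucleus, no notion of support with values in a set can
classify the localising subcategories. The global form of these results is
as follows.

\begin{theorem}\label{th:global}
The following are equivalent.
\begin{enumerate}
\item All elements of order $p$ in $G$ have $p$-nilpotent centralisers.
\item The localising subcategories of $\StMod(kG)$ form a set.
\item Each closed point of $V_G$ is the support of only finitely many thick
subcategories of $\stmod(kG)$.
\item The lattice of thick subcategories of $\stmod(kG)$ is distributive.
\end{enumerate}
\end{theorem}

Gratz and Stevenson~\cite{GS} recently proved that the thick subcategories
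of $\Db(kG)$ form a distributive lattice exactly when $G$ is $p$-nilpotent,
and asked which groups satisfy~(4). They observed that (1) implies (4) if
$kG$ has only one block, and that (4) fails for $\bZ/3\times\Sigma_3$ in
characteristic three. Theorem~\ref{th:global} answers their question.
For the principal block, Theorem~\ref{th:localising}\,(1) follows quickly
from \cite{Be1,BIK3}, and the decomposition of the category at a closed
point into blocks was studied by Carlson and Rickard~\cite{CR}. The general
problem of whether localising subcategories form a set is discussed by
Krause and Stevenson~\cite{KS}.

The main step is to find a projective line at every point of the nucleus of
every finite group. More precisely, we associate to each representation $M$
of the Kronecker quiver a $kG$-module $X(M)$, and we construct a homological
functor which takes $X(M)$ to an iterated extension of twists of $M$
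(Corollary~\ref{co:line}). The construction, in Section~\ref{se:perfect},
starts from Benson's squeezed resolution~\cite{Be2} for a section of
$C_G(E)$. If some term has a repeated summand, tilting produces a double
arrow. If not, the resolution is eventually periodic, and we obtain the
projective line by gluing two Verdier quotients along a periodicity
isomorphism.

One-parameter families of Kronecker modules then give
Theorem~\ref{th:thick}. For Theorem~\ref{th:localising}\,(2) we need large
ones as a tool. These are provided in Section~\ref{se:filtered}, in the
spirit of Ringel~\cite{Ri2}, using a theorem of G\"obel and May~\cite{GM}.
Theorem~\ref{th:localising}\,(1) is proved in Section~\ref{se:outside}, and
the remaining statements in Section~\ref{se:inside}.\bigskip

\noindent
{\bf Notation.} In a triangulated category with shift $\Sigma$, we set
$\Hom^j(X,Y)=\Hom(X,\Sigma^jY)$, and $\Hom^*(X,Y)$ is the direct sum of
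these. We write $X\perp Y$ if $\Hom^*(X,Y)=0$. Morphisms in the stable
module category are underlined. The thick and localising subcategories
generated by $X$ are $\Thick(X)$ and $\Loc(X)$. Unadorned tensor products are
over the ground field, and ${}^gX$ is the twist of $X$ by a group
automorphism or a conjugation $g$.

\section{Supports and the nucleus}\label{se:supports}

We begin by recalling what we need from \cite{BIK1,BIK2,BIK3}. For
$\fp\in V_G$ and $Y$ in $\StMod(kG)$ there are natural maps
$Y\to Y_\fp\leftarrow\Gamma_\fp Y$. Both functors are given by tensoring with
an idempotent object of $\Loc(k)$. If $Q$ is finite dimensional then
$\sHom^*(Q,Y_\fp)=\sHom^*(Q,Y)_\fp$, and $\fp$ acts locally nilpotently on
$\sHom^*(Q,\Gamma_\fp Y)$. The support of $Y$ is the set of $\fp$ with
$\Gamma_\fp Y\ne0$. For finite dimensional $Y$, it is the closed set of $\fp$
with $Y_\fp\ne 0$. Restriction to a subgroup takes supports to their inverse
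images, and induction takes them to their images.

The Koszul object $Y\kos\fp$ is the tensor product of $Y$ with the cones of
finitely many homogeneous generators of $\fp$. It lies in $\Thick(Y)$, its
support is the intersection of that of $Y$ with the closure of $\fp$, and
$\Gamma_\fp Y\in\Loc(Y\kos\fp)$. We shall also use that
$\Loc(\cC)\cap\stmod(kG)=\cC$ for every thick subcategory $\cC$ of
$\stmod(kG)$, see Neeman~\cite{Ne}.

\begin{theorem}[\cite{BIK2,BIK3}]\label{th:BIK}
For every module $Y$ we have $\Loc(Y)=\Loc(\Gamma_\fp Y\mid\fp\in V_G)$.
Support gives a bijection from the localising subcategories closed under
tensoring with simple modules to the subsets of $V_G$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{Be1}}]\label{th:Benson}
As a thick subcategory, $\stmod(B_0(kG))$ is generated by $k$ together with
modules whose support is contained in $\Theta_G$.
\end{theorem}

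Fix $\fp$ and $E$ as in Theorem~\ref{th:localising}. By Quillen~\cite{Qu},
$E$ is conjugate into every elementary abelian subgroup $E'$ such that $\fp$
is in the image of $V_{E'}$. So $\fp\in\Theta_G$ if and only if $C_G(E)$ is
not $p$-nilpotent.

\begin{definition}\label{def:H}
We set $C=C_G(E)$, $N=N_G(E)$, $L=E\,O^p(C)$ and $H=L/E$. We write
$\Phi\colon\Db(kH)\to\stmod(kG)$ for inflation to $L$, followed by induction
to $G$, followed by Rickard's quotient functor~\cite{Rk2}.
\end{definition}

Thus $E$ is central in $L$, $L$ is normal in $N$, and $O^p(H)=H$. If $C$ is
$p$-nilpotent then $H$ is a $p'$-group. Conversely, if $H$ is a $p'$-group
then $L=E\times O$ by the Schur--Zassenhaus theorem, and $O$ is a normal
$p$-complement in $C$. So $p$ divides $|H|$ exactly when $\fp\in\Theta_G$.

\begin{lemma}\label{le:block}
Let $b$ be the principal block idempotent of $kG$. If $Y$ is a perfect
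complex in the principal block of $kH$, then $((1-b)\Phi Y)_\fp=0$.
\end{lemma}
\begin{proof}
The principal block idempotent $c$ of $kL$ is central in $kN$. It is also
the principal block idempotent of $kC$, because block idempotents are
supported on $p'$-elements, and those of $C$ lie in $L$. It is enough to
treat $Y=kLc\otimes_{kE}k$. Then $(1-b)\Phi Y$ is a summand of the
permutation module $k(G/E)$. Brauer's third main theorem says that
$\mathrm{Br}_E(b)=c$, so the Brauer quotient of this summand at $E$ is
$(1-c)\,k(N/E)\,c=0$. Hence its indecomposable summands have proper subgroups
of $E$ as vertices~\cite{Br}, and $\fp$ is not in its support.
\end{proof}

We write $C^*BE$ for the complex of $kH$-modules obtained by applying
$\Hom_{kE}(-,k)$ to a minimal projective resolution of $k$ over $kL$. Since
$E$ is central in $L$, the action of $H$ on its cohomology is trivial. As it
is the homotopy colimit of its bounded truncations, it lies in
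$\Loc(k)\subseteq\DD(kH)$.

\begin{lemma}\label{le:Hom}
For perfect complexes $Q$ and $Y$ over $kH$, there are natural isomorphisms
\begin{align*}
\Hom^*_{\DD(kL)}(Q,Y)&\cong\Hom^*_{\DD(kH)}(Q,Y\otimes C^*BE),\\
\sHom^*(\Phi Q,(\Phi Y)_\fp)&\cong
\bigoplus_{g\in N/L}\Hom^*_{\DD(kL)}(Q,{}^gY)_\fp.
\end{align*}
The latter is finitely generated over $H^*(G,k)_\fp$, and it is non-zero if
$\Hom^*_{\DD(kH)}(Q,Y)\ne0$.
\end{lemma}
\begin{proof}
The first isomorphism is the adjunction between inflation and derived
$E$-fixed points. For the second, stable and derived homomorphisms agree in
large degrees, so they agree after localising at $\fp$. By Frobenius
reciprocity, it remains to show that
\[ \Hom^*_{\DD(kL)}(Q,k(G\smallsetminus N)\otimes_{kL}Y)_\fp=0. \]
For this we may take $Q=Y=kH$. We then have a direct sum of modules
$H^*(E\cap{}^gE,k)_\fp$ with $g\notin N$, and these vanish by the minimality
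of $E$. Finite generation follows from the Evens--Venkov theorem.

For the last statement we use the coaction argument of Broto and
Henn~\cite{BH}. Let $Z=\Hom_k(Q,Y)$, and let $d$ be the lowest degree in
which $H^*(H,Z)$ is non-zero. The spectral sequence
$H^*(H,Z)\otimes H^*(E,k)\Rightarrow H^*(L,Z)$ shows that $d$ is also the
lowest degree for $H^*(L,Z)$. Choose $0\ne z\in H^d(L,Z)$. Since $E$ acts
trivially on $Z$, multiplication $\mu\colon E\times L\to L$ induces
\[ \mu^*\colon H^*(L,Z)\to H^*(E,k)\otimes H^*(L,Z), \]
and $\mu^*(z)=1\otimes z$. For $a\in H^*(G,k)$, the component of $\mu^*(az)$
in $H^*(E,k)\otimes H^d(L,Z)$ is $\res_{G,E}(a)\otimes z$. So the annihilator
of $z$ lies in the kernel of $\res_{G,E}$, which is contained in $\fp$.
\end{proof}

\section{Points outside the nucleus}\label{se:outside}

\begin{lemma}\label{le:minimal}
If $\fp\notin\Theta_G$, the principal block part of $\cT(\fp)$ is minimal.
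\end{lemma}
\begin{proof}
By Theorem~\ref{th:Benson} this subcategory is $\Loc(\Gamma_\fp k)$, so it is
contained in $\Loc(k)$. Let $Y$ be a non-zero object of it. By
Theorem~\ref{th:BIK}, $\Gamma_\fp k$ lies in the localising subcategory
generated by the $Y\otimes S$ with $S$ simple. If $S$ is in the principal
block, then $Y\otimes S\cong Y\otimes\Gamma_\fp S$ is in $\Loc(Y)$. If it is
not, then $Y\otimes S\in\Loc(S)$ has no component in the principal block.
Projecting to that block gives $\Gamma_\fp k\in\Loc(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:localising}\,(1)]
Here $L=E\times O$ with $O=O_{p'}(C)$. So $kL$ is a product of matrix
algebras over $kE$, one for each simple $kO$-module $S$. Let
$\cT'\subseteq\StMod(kL)$ consist of the modules supported on the finitely
many primes $\fq$ over $\fp$. By Theorem~\ref{th:BIK} for $E$, the localising
subcategories of $\cT'$ correspond to sets of pairs $(\fq,S)$. The minimal
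ones are mutually orthogonal, because distinct primes over $\fp$ are
incomparable.

Restriction and induction give functors between $\cT(\fp)$ and $\cT'$. The
trivial $kH$-module is projective, so by Lemma~\ref{le:block} the non-zero
object $\Gamma_\fp k(G/L)$ is in the principal block. By
Lemma~\ref{le:minimal}, it generates $\Loc(\Gamma_\fp k)$. Tensoring with
$Y\in\cT(\fp)$, we obtain
\[ \Loc(\ind\res Y)=\Loc(Y). \]
In the other direction, if $g\notin N$ then $V_{L\cap{}^gL}$ has no point
over $\fp$. So for $Z\in\cT'$ the Mackey formula reduces to
\[ \res\ind Z\cong\bigoplus_{g\in N/L}{}^gZ. \]
These two formulas show that taking inverse images under $\ind$ and $\res$
gives mutually inverse bijections between the localising subcategories of
$\cT(\fp)$ and the $N$-stable localising subcategories of $\cT'$.

Thus the minimal localising subcategories of $\cT(\fp)$ correspond to the
orbits, and together they generate $\cT(\fp)$. Each is generated by an
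induced module, so they are mutually orthogonal by Frobenius reciprocity.
Hence $\cT(\fp)$ is their direct product.
\end{proof}

\begin{proposition}\label{pr:distributive}
If $\Theta_G=\varnothing$, then the localising subcategories of $\StMod(kG)$
correspond to the sets of minimal ones, and the thick subcategories of
$\stmod(kG)$ form a distributive lattice.
\end{proposition}
\begin{proof}
The first statement follows from Theorems~\ref{th:BIK}
and~\ref{th:localising}\,(1). The map $\cC\mapsto\Loc(\cC)$ on thick
subcategories is injective and preserves joins, so it suffices to show that
it preserves binary meets. Let $Y$ and $Y'$ be finite dimensional, and let
$\cM\subseteq\cT(\fr)$ be a minimal localising subcategory contained in
$\Loc(Y)\cap\Loc(Y')$. We must find $Z\in\Thick(Y)\cap\Thick(Y')$ with
$\cM\subseteq\Loc(Z)$.

Let $\ell$ be the Bousfield localisation with kernel $\Loc(Y')$. Its image
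$Y'^\perp$ is also localising, since $Y'$ is compact. So $\ell$ commutes with
tensoring by objects of $\Loc(k)$. For finite dimensional $Z$, let $D(Z)$ be
the set of $\fp$ with $\ell Z_\fp\ne0$. This is the closed set defined by the
annihilator of the natural map $Z\to\ell Z$. Consider those $Z\in\Thick(Y)$
which are supported in the closure of $\fr$ and satisfy
$\cM\subseteq\Loc(Z)$. One example is $Y\kos\fr$. Choose such a $Z$ with
$D(Z)$ minimal. If $D(Z)$ is empty then $Z\in\Thick(Y')$, and we are done.

Otherwise, let $\fp$ be a minimal prime in $D(Z)$. Then $\ell Z_\fp$ has
support $\{\fp\}$, so $\ell\Gamma_\fp Z\to\ell Z_\fp$ is an isomorphism. If a
minimal factor $\cM'$ of $\cT(\fp)$ is not contained in $\Loc(Y')$, then
$(Y'\kos\fp)_\fp$ has no component in $\cM'$. So $Y'\kos\fp\perp\cM'$, and the
local nilpotence of $\fp$ gives $Y'\perp\cM'$. It follows that
$\Gamma_\fp Z\to\ell\Gamma_\fp Z$ has a section, and therefore so does
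$Z_\fp\to\ell Z_\fp$. Thus
\[ Z_\fp=Z'\oplus Z'',\qquad Z'\in\Loc(Y'),\quad Y'\perp Z''. \]
Since $\fr\subseteq\fp$, we have $\cM\subseteq\Loc(Z_\fp)$. As $\cM$ cannot be
contained in $\Loc(Z'')$, it is contained in $\Loc(Z')$.

Write the projection onto $Z''$ as a fraction $f/s$, with
$f\in\sHom^*(Z,Z)$ homogeneous and $s\notin\fp$. Then $\cone(f)_\fp$ is a sum
of two shifts of $Z'$. So $\cone(f)$ satisfies the conditions imposed on $Z$,
and $D(\cone(f))\subseteq D(Z)\smallsetminus\{\fp\}$. This is a
contradiction.
\end{proof}

\section{Filtered modules}\label{se:filtered}

To tell localising subcategories apart, we use a transfinite version of
Ringel's process of simplification~\cite{Ri1}.

\begin{definition}\label{def:rigid}
Let $\cS$ be a set of non-zero modules over a ring. An
\emph{$\cS$-filtration} of a module $M$ is a chain of submodules
$F_\alpha M$, indexed by ordinals and running from $0$ to $M$, with unions at
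limit ordinals, in which each factor $F_{\alpha+1}M/F_\alpha M$ is zero or
isomorphic to a member of $\cS$. We say that $\cS$ is \emph{rigid} if the
following hold.
\begin{enumerate}
\item[(a)] Every non-zero map between members of $\cS$ is an isomorphism.
\item[(b)] For every $\cS$-filtration of a module $M$, and every non-zero map
$f\colon S\to M$ with $S\in\cS$, the least $\alpha$ with
$f(S)\subseteq F_\alpha M$ is a successor.
\end{enumerate}
Note that (b) is automatic for finitely generated modules.
\end{definition}

\begin{lemma}\label{le:wide}
If $\cS$ is rigid, the class of $\cS$-filtered modules is closed under
extensions, direct sums, kernels and cokernels, and hence under colimits.
\end{lemma}
\begin{proof}
Extensions and sums are clear. Let $f\colon M\to M'$ be a map of
$\cS$-filtered modules. We prove by induction on $\gamma$ that, for each
$\alpha$, the image of $f(F_\gamma M)\cap F_{\alpha+1}M'$ in
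$F_{\alpha+1}M'/F_\alpha M'$ is either zero or everything. This assertion
passes to limit ordinals, and it implies that the induced filtration of
$M''=M'/f(F_\gamma M)$ is an $\cS$-filtration.

For the successor step, consider the induced map
$\bar f\colon F_{\gamma+1}M/F_\gamma M\to M''$. If it is non-zero, then by (a)
and (b) it lands in some $F_{\alpha+1}M''$ and maps isomorphically onto
$F_{\alpha+1}M''/F_\alpha M''$. Factoring out its image kills this factor and
leaves the others unchanged. This completes the induction, so the cokernel
of $f$ is $\cS$-filtered. Each $\bar f$ is zero or injective, so the
submodules $\ker(f)\cap F_\gamma M$ form an $\cS$-filtration of the kernel.
\end{proof}

\begin{corollary}\label{co:wide}
Let $h$ be a homological functor to a module category, which preserves
direct sums and satisfies $h(\Sigma Y)\cong h(Y)$. If $\cS$ is rigid, the
objects $Y$ such that $h(Y)$ is $\cS$-filtered form a localising subcategory.
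\qed
\end{corollary}

A \emph{Kronecker module} $M$ consists of two vector spaces and two linear
maps $m_0,m_1\colon M_0\to M_1$. Its twist ${}^\sigma M$ by
$\sigma\in GL_2(k)$ has the same spaces, and the maps $\sum_j\sigma_{ij}m_j$.
The next proposition is needed only for Theorem~\ref{th:localising}\,(2).

\begin{proposition}\label{pr:large}
For each finite subset $\Xi\subseteq GL_2(k)$ and each infinite cardinal
$\kappa$, there is a Kronecker module $M$ of dimension at least $\kappa$ such
that $\{{}^\sigma M\mid\sigma\in\Xi\}$ is rigid.
\end{proposition}
\begin{proof}
A Kronecker module $M$ is the same as a map of sheaves
$M_0\otimes\cO(-1)\to M_1\otimes\cO$ on $\bP^1$. Write $\widetilde M$ for the
cokernel. The modules for which this map is injective are closed under
extensions and directed unions, and on them $M\mapsto\widetilde M$ is exact
and fully faithful. By the Beilinson resolution, every quasi-coherent sheaf
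$\cF$ with $H^1(\cF(-1))=0$ comes from such a module. Twisting by $\sigma$
corresponds to pulling back along an automorphism of $\bP^1$, which is the
identity only if $\sigma$ is scalar.

Let $\Pi$ be the finite set of non-identity automorphisms arising from the
matrices $\sigma^{-1}\sigma'$ with $\sigma,\sigma'\in\Xi$. Choose distinct
closed points $z_0,\dots,z_4$ such that $\phi(z_i)\ne z_j$ for all $i,j$ and
all $\phi\in\Pi$. Let $k(t)$ be the function field of $\bP^1$. By G\"obel and
May~\cite{GM}, there is a $k(t)$-vector space $A$ of dimension $\kappa$ with
subspaces $A_1,\dots,A_4$, such that only the scalar endomorphisms preserve
all four. In particular the $A_i$ span $A$, since otherwise an endomorphism
of rank one would kill them all.

Let $I$ be the free $\cO_{z_0}$-module on a basis of $A$, let $\hat I$ be its
completion, and let $W=\hat I\otimes_{\cO_{z_0}}k(t)$. This contains $A$
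properly. For each closed point $z$, we define a proper $\cO_z$-submodule
$W_z$ spanning $W$. Set $W_{z_0}=\hat I$. For $1\le i\le4$, let $W_{z_i}$ be
the sum of $A_i$ and the free module on a basis of a complement to $A_i$ in
$W$. By rescaling, choose a basis $\mathcal B$ of $W$ which lies in all five of
these. For the remaining points, let $W_z$ be free on $\mathcal B$. Then
\begin{equation}\label{eq:divisible}
\bigcap_j\fm_z^jW_z=
\begin{cases}A_i&\text{if }z=z_i,\ 1\le i\le 4,\\0&\text{otherwise.}\end{cases}
\end{equation}
The $W_z$ are the stalks of a quasi-coherent subsheaf $\cF$ of the constant
sheaf $W$. It contains the free sheaf on $\mathcal B$, with torsion quotient,
so $H^1(\cF(-1))=0$. Thus $\cF=\widetilde M$ for a module $M$ of dimension at
least $\kappa$.

For condition (a), consider a map $\cF\to\phi^*\cF$. It is determined by a
semilinear map $f\colon W\to W$ with $f(W_z)\subseteq W_{\phi(z)}$. If
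$\phi\in\Pi$, then $f$ kills each $A_i$ by \eqref{eq:divisible}, so it kills
$I$. As $\hat I=I+\fm_{z_0}^j\hat I$ for all $j$, another application of
\eqref{eq:divisible} gives $f=0$. If $\phi$ is the identity, then $f$
preserves each $A_i$, so it acts on $A$ as a scalar $c\in k(t)$. We have
$c\in\cO_{z_0}$ because $cI\subseteq\hat I$, and the same argument gives
$f-c=0$. Since $c$ preserves each $W_z\ne W$, it has no poles, and so
$c\in k$. This proves~(a).

For condition (b), after twisting we may take the map to be
$f\colon M\to M'$, where the non-zero factors of $M'$ have associated sheaves
$\cF$ or $\phi^*\cF$ with $\phi\in\Pi$. Let $J_\alpha$ be the stalk at $z_0$ of
the sheaf associated to $M'/F_\alpha M'$. It is filtered by torsion-free
modules containing no copy of $k(t)$, so it is torsion-free. It contains no
copy of $k(t)$ either, since such a copy would lie in the first term of the
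filtration that it meets, and would embed in a factor. Hence
$\bigcap_j\fm_{z_0}^jJ_\alpha=0$.

It follows that the kernels $Z_\alpha$ of the maps $\hat I\to J_\alpha$ are
closed in $\hat I$, with torsion-free quotients. They form a chain with
unions at limit ordinals. Suppose that
$Z_{\alpha_1}\subsetneq Z_{\alpha_2}\subsetneq\cdots$, and let
$\alpha=\sup\alpha_i$. Then $Z_\alpha$ is a complete metric space, and is the
union of the closed subgroups $Z_{\alpha_i}$. By the Baire category theorem,
some $Z_{\alpha_i}$ contains $\fm_{z_0}^jZ_\alpha$ for some $j$. Torsion-freeness
gives $Z_{\alpha_i}=Z_\alpha$, a contradiction. So the chain takes only
finitely many values, and the least $\alpha$ with $Z_\alpha=\hat I$ is not a
limit. This is the least $\alpha$ with $f(M)\subseteq F_\alpha M'$, because a
map to a torsion-free sheaf vanishes if it vanishes on one stalk.
\end{proof}

\section{Pencils}\label{se:pencils}

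In a $k$-linear triangulated category, suppose that $Q_0\perp X_0$ and
$Q_1\perp X_1$, and set
\[ U=\Hom^*(Q_1,\Sigma X_0),\qquad U'=\Hom^*(Q_0,X_1). \]
Given $q\colon Q_0\to Q_1$ and $x\colon X_0\to X_1$, choose a triangle
$X_0\xrightarrow{x}X_1\to Y\to\Sigma X_0$. Its long exact sequences give the
isomorphisms in the composite
\[ \langle q,x\rangle\colon U\cong\Hom^*(Q_1,Y)\xrightarrow{\ q^*\ }
\Hom^*(Q_0,Y)\cong U'. \]
This is a Toda bracket with zero indeterminacy. It is bijective if and only
if $\cone(q)\perp\cone(x)$.

Every commutative square extends to a map of triangles. So the bracket does
not depend on the triangle chosen, and it is natural for commutative squares
in the variable $x$. In particular,
\begin{equation}\label{eq:natural}
\langle q,gxf\rangle=g_*\circ\langle q,x\rangle\circ(\Sigma f)_*
\end{equation}
whenever both sides are defined. The bracket is compatible with finite direct
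sums in the variable $x$, and with all direct sums if $Q_0$ and $Q_1$ are
compact. Together with \eqref{eq:natural}, this shows that it is linear in
$x$. Replacing $x$ by $\Sigma x$ only changes its sign.

\begin{definition}
Let $n\ge0$ be even. A \emph{pencil} $X$ of \emph{period} $n$ consists of two
objects and two maps $x_0\colon X_0\to X_1$ and
$x_1\colon\Sigma^nX_0\to X_1$.

A \emph{system} consists of two vector spaces and four linear maps
$\beta_{ij}\colon U\to U'$, $0\le i,j\le1$. If $Q$ and $X$ are pencils with
$Q_0\perp X_0$ and $Q_1\perp X_1$, we write $\langle Q,X\rangle$ for the
system with $\beta_{ij}=\langle q_i,x_j\rangle$, forgetting the gradings.

A matrix $\sigma\in GL_2(k)$ defines a system $\Delta_\sigma$ with $U=U'=k$.
For a finite set $\Xi\subseteq GL_2(k)$, we say that $X$ is
\emph{$\Xi$-good} for $Q$ if $\langle Q,X\rangle$ is defined, and is filtered
by the $\Delta_\sigma$ with $\sigma\in\Xi$.
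\end{definition}

Systems are the modules over a path algebra, and any set of systems of the
form $\Delta_\sigma$ is rigid.

\begin{lemma}\label{le:good}
In the derived category or the stable module category of a finite group, let
$Q$ be a pencil of compact objects. If $X$ is $\Xi$-good for $Q$, then so is
$X\otimes Z$ for every $Z\in\Loc(k)$.
\end{lemma}
\begin{proof}
The orthogonality conditions persist because the $Q_i$ are compact. Now apply
Corollary~\ref{co:wide} to the functor $Z\mapsto\langle Q,X\otimes Z\rangle$
on $\Loc(k)$.
\end{proof}

\section{Pencils of perfect complexes}\label{se:perfect}

In this section $H$ is any finite group of order divisible by $p$ with
$O^p(H)=H$. Our goal is the following.

\begin{theorem}\label{th:pencils}
Let $d$ be a positive integer. There are a finite set $\Xi\subseteq GL_2(k)$,
and pencils $Q$ and $X$ of perfect complexes in the principal block of $kH$,
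with a common period $n\ge 0$ divisible by $2d$, such that
\begin{enumerate}
\item ${}^gX$ is $\Xi$-good for $Q$, for every automorphism $g$ of $H$, and
\item $\langle Q,X\rangle\ne0$.
\end{enumerate}
\end{theorem}

Write $B$ for the principal block, $P$ for the projective cover of $k$, and
$R$ for the direct sum of the projective covers $P_S$ of the other simple
$B$-modules $S$. The hypotheses say that $P\ne k$ and $\Ext^1_{kH}(k,k)=0$. So
there is a non-trivial simple module $S$ with $\Ext^1_{kH}(k,S)\ne0$.

The algebra $\Lambda=\End_B(R)$ is symmetric, and the exact functor
$e=\Hom_B(R,-)$ identifies $\add(R)$ with the finitely generated projective
$\Lambda$-modules. A minimal projective resolution of $eP$ therefore lifts to
a complex
\begin{equation}\label{eq:squeezed}
\cdots\to R_2\to R_1\to P,\qquad R_j\in\add(R),
\end{equation}
whose differentials are radical maps. This is the squeezed resolution
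of~\cite{Be2}.

Let $K$ be the tensor product of the cones of a homogeneous system of
parameters for $H^*(H,k)$. It is a perfect complex in $\Thick(k)$. An
operator of positive degree cannot be bijective on a non-zero graded space
which is bounded below. So for $Y$ and $Z$ in $\Db(kH)$ we have
\begin{equation}\label{eq:K}
\Hom^*(Y,Z)\ne0\quad\Longrightarrow\quad\Hom^*(Y,Z\otimes K)\ne0.
\end{equation}

The first case uses an iterated form of the Okuyama--Rickard tilting
complexes, compare~\cite{AI}.

\begin{proposition}\label{pr:repeated}
If some $R_m$ has a summand $P_S\oplus P_S$, then Theorem~\ref{th:pencils}
holds with $n=0$.
\end{proposition}
\begin{proof}
Let $T_0$ be the complex $R_m\to\dots\to R_1\to P$, with $P$ in degree zero,
and let $T=T_0\oplus\Sigma^mR$. This generates the perfect complexes over
$B$. We have $\Hom^j(R,T_0)=H^j(eT_0)=0$ for $j\ne-m$. Filtering the first
variable by its terms, we deduce that $\Hom^j(T_0,T_0)=0$ for $j>0$. Since
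$B$ is symmetric, $\Hom^j(Y,Z)$ is dual to $\Hom^{-j}(Z,Y)$ for perfect $Y$
and $Z$. Hence $T$ is a tilting complex. By Rickard~\cite{Rk1}, $\Hom(T,-)$
identifies the objects $Y\in\Db(B)$ satisfying $\Hom^j(T,Y)=0$ for $j\ne0$
with the finite dimensional $\End(T)$-modules, and short exact sequences of
modules give triangles.

The complex $T_0$ is indecomposable. Indeed, a summand not involving $P$ is a
minimal complex over $\add(R)$. After applying $e$, it has cohomology in its
top degree, so it is concentrated in degree $-m$. It is then a summand of
$R_m$ killed by the differential, and is zero by minimality. Since
$\Hom^*(T,k)=\Hom(T_0,k)$ is one dimensional, the simple $\End(T)$-module
belonging to $T_0$ corresponds to $k$. Write $S'^\dagger$ for the object
corresponding to the simple module belonging to $\Sigma^mP_{S'}$.

Set $Q_0=T_0$ and $Q_1=\Sigma^mP_S$, and let $q_0,q_1$ be given by the two
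projections $R_m\to P_S$. We claim that they are linearly independent modulo
the square of the radical of $\End(T)$. As $\Ext^1_{kH}(k,k)=0$, the quiver of
$\End(T)$ has no loop at $T_0$. So a map $Q_0\to Q_1$ in the square of the
radical is a sum of composites $T_0\to\Sigma^mP_{S'}\to\Sigma^mP_S$ in which
the second map is radical. The component $R_m\to P_S$ of such a map is
radical, as is that of a null homotopic map. But for a non-zero linear
combination of $q_0$ and $q_1$, this component is split surjective. This
proves the claim.

Now set $X_0=\bigoplus_{S'}\Sigma^{-1}S'^\dagger$, summed over all
non-trivial simple $B$-modules, and $X_1=k$. Then $Q_i\perp X_i$, and $U$ and
$U'$ are one dimensional. By the claim, there are extensions
$0\to k\to Y\to S^\dagger\to0$ of $\End(T)$-modules on which $q_0$ and $q_1$
act by any two prescribed scalars. In other words, the linear map
\[ \Hom(X_0,X_1)\to k^2,\qquad
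x\mapsto(\langle q_0,x\rangle,\langle q_1,x\rangle) \]
is surjective.

An automorphism $g$ of $H$ fixes $T_0$ and $R$ up to isomorphism, so it
permutes the $S'^\dagger$. After choosing isomorphisms ${}^gX_i\cong X_i$, the
map $x\mapsto{}^gx$ is a linear automorphism of $\Hom(X_0,X_1)$. Thus
$\det(\langle q_i,{}^gx_j\rangle)$ is a non-zero polynomial function of
$(x_0,x_1)$. Since $k$ is infinite, we may choose $(x_0,x_1)$ so that all
these matrices are invertible, and we let $\Xi$ be the set of them.

Finally, replace $X$ by $X\otimes K$ to make it perfect. Conditions (1) and
(2) are preserved, by Lemma~\ref{le:good} and \eqref{eq:K}.
\end{proof}

For the rest of the section, we assume that no $R_m$ has a repeated
indecomposable summand. In particular, the $R_m$ have bounded dimension.
Everything above is defined over a finite splitting field $\bF\subseteq k$
for $H$, if we choose the parameters for $K$ there. We work over $\bF$,
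keeping the same notation, and extend scalars at the end.

In $\cD=\Db(B)$, let $\cA=\Thick(\bF)$ and $\cR=\Thick(R)$. Since $R$ is
projective and injective, with no trivial module in its top or socle, we have
$\cA\perp\cR$ and $\cR\perp\cA$. So $\cA\oplus\cR$ is thick. Form the Verdier
quotients
\[ \cD_+=\cD/\cR,\qquad\cD_-=\cD/\cA,\qquad\cD_0=\cD/(\cA\oplus\cR), \]
and write $\Hom_+$, $\Hom_-$ and $\Hom_0$ for their morphisms. The functor $e$
induces equivalences $\cD_-\simeq\Db(\Lambda)$ and
$\cD_0\simeq\stmod(\Lambda)$, by Miyachi~\cite{Mi} and Rickard~\cite{Rk2}. For
any two mutually orthogonal thick subcategories, Balmer and Favi~\cite{BF}
provide a Mayer--Vietoris exact sequence
\begin{equation}\label{eq:MV}
\cdots\to\Hom^j(Y,Z)\to\Hom^j_+(Y,Z)\oplus\Hom^j_-(Y,Z)\to
\Hom^j_0(Y,Z)\to\cdots.
\end{equation}
The gluing in the next lemma is also an instance of their technique.

\begin{lemma}\label{le:glue}
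Let $Y$ and $Z$ be perfect complexes in $\cD$.
\begin{enumerate}
\item We have $\Hom^j_-(Y,Z)=0$ for $j\ll0$, and $\Hom^j_+(Y,Z)=0$ for $j\gg0$.
\item There is an isomorphism $\tau\colon\Sigma^nY\to Y$ in $\cD_0$ with $n$
positive and even.
\item After replacing $\tau$ by any sufficiently high power, there is a
pencil of perfect complexes $y_0\colon Y\to Y_1$, $y_1\colon\Sigma^nY\to Y_1$
such that $\cone(y_0)\in\cR$, $\cone(y_1)\in\cA$, and $y_1=y_0\tau$ in $\cD_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first assertion holds in $\Db(\Lambda)$. For the second, suppose that
$Z$ lives in degrees at most $a$. A morphism in $\Hom^j_+(Y,Z)$ is
represented by a map $Y\to\Sigma^j\cone(Z'\to Z)$, where $Z'$ is a bounded
complex over $\add(R)$. The map $Z'\to Z$ factors through the brutal
truncation of $Z'$ to degrees at most $a$. So we may take the cone to live in
these degrees. As $Y$ is perfect, the map is zero once $j$ exceeds a bound
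depending only on $Y$ and $a$.

(2) In $\stmod(\Lambda)$, the objects whose syzygies have bounded dimension
form a thick subcategory. It contains $eP$, and therefore the image of $Y$.
Over $\bF$ there are only finitely many modules of each dimension, so two of
its syzygies are isomorphic.

(3) By (1) and \eqref{eq:MV}, for high powers $\tau$ lifts to a morphism
$\tau_+$ in $\cD_+$, and $\tau^{-1}$ lifts to a morphism $\tau_-$ in $\cD_-$.
Write $\tau=s^{-1}f$, where $f\colon\Sigma^nY\to Y'$ and $s\colon Y\to Y'$
have cones $A_f\oplus R_f$ and $A_s\oplus R_s$ in $\cA\oplus\cR$. Let $Y_1$ be
the fibre of $Y'\to A_s\oplus R_f$. Comparing triangles, we obtain
isomorphisms $u_+\colon Y\to Y_1$ in $\cD_+$ and $u_-\colon\Sigma^nY\to Y_1$
in $\cD_-$, compatible with the maps to $Y'$. So $u_-=u_+\tau$ in $\cD_0$.

By \eqref{eq:MV}, there is a map $y_0$ in $\cD$ with images $u_+$ and
$u_-\tau_-$, and a map $y_1$ with images $u_+\tau_+$ and $u_-$. Their cones lie
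in $\cR$ and $\cA$ respectively. In particular, $Y_1$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pencils}]
By Proposition~\ref{pr:repeated}, we may assume that we are in the situation
just described. Choose a simple module $S$ with $\Ext^1(\bF,S)\ne0$, and set
$Q_0=P$ and $X_0=S\otimes K$. Then $X_0$ is perfect and lies in $\Thick(S)$. So
$P\perp{}^gX_0$ for every automorphism $g$.

We claim that $\Hom^*_0(P,X_0)\ne0$. Otherwise $X_0$ is zero in $\cD_0$, since
it lies in the thick subcategory generated by $P$ there. So
$X_0\in\cA\oplus\cR$. Its component in $\cA$ is zero because $P\perp X_0$. But
then $\bF\perp X_0$, contradicting \eqref{eq:K}.

Choose isomorphisms $\tau_Q$ and $\tau_X$ for $Q_0$ and $X_0$ as in
Lemma~\ref{le:glue}\,(2), with the same $n$. The map
$w\mapsto{}^g\tau_X\circ w\circ\tau_Q^{-1}$ is a degree zero automorphism of
$\Hom^*_0(Q_0,{}^gX_0)$. It commutes with composition by $\tau_Q$, so it is
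determined by its effect in $n$ consecutive degrees. Since $\bF$ is finite, it
has finite order. Replacing $\tau_Q$ and $\tau_X$ by a common power, we may
assume that all these automorphisms are trivial, that $2d$ divides $n$, and
that Lemma~\ref{le:glue}\,(3) applies. This gives the pencils $Q$ and $X$.

Fix $g$, and write $Z={}^gX$, with maps $z_0$ and $z_1$. Set
\[ W=\Hom^*_0(Q_0,Z_0),\qquad W_\pm=\Hom^*_\pm(Q_0,Z_0). \]
Write $\tau$ for the common action of $\tau_Q$ and ${}^g\tau_X$ on $W$, which
has degree $-n$. Since $Q_0\perp Z_0$, the sequence \eqref{eq:MV} gives
$W=W_+\oplus W_-$.

Identify $\Hom^*_0(Q_1,Z_1)$ with $W$ by means of $q_0$ and $z_0$. These maps
are invertible in $\cD_+$, so $\Hom^*_+(Q_1,Z_1)$ maps isomorphically onto
$W_+$. The maps $q_1$ and $z_1$ are invertible in $\cD_-$, so
$\Hom^*_-(Q_1,Z_1)$ maps isomorphically onto
${}^g\tau_X\,W_-\,\tau_Q^{-1}=W_-$. Now \eqref{eq:MV} shows that
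$Q_1\perp Z_1$. So the system $\langle Q,Z\rangle$ is defined, and it is finite
dimensional.

The brackets $\beta_{01}$ and $\beta_{10}$ are bijective, since in each case
one cone lies in $\cA$ and the other in $\cR$. To compute $\beta_{00}$, let
$Y=\cone(z_0)\in\cR$. Maps to $Y$ may be computed in $\cD_-$, as
$\cA\perp Y$. In $\cD_-$, the morphisms $z_1^{-1}z_0$ and $q_1^{-1}q_0$ both
act on $W_-$ as the injective map $\tau^{-1}$. From the first we obtain, up to
a shift,
\[ \Hom^*(Q_0,Y)\cong W_-/\tau^{-1}W_-, \]
and the second acts as zero on this quotient. Thus $\beta_{00}=0$. The same
argument in $\cD_+$, with $\cone(z_1)\in\cA$ and $W_+/\tau W_+$, gives
$\beta_{11}=0$.

Extend scalars to $k$, and put $\beta_{01}^{-1}\beta_{10}$ in triangular form.
This filters $\langle Q,Z\rangle$ by systems $\Delta_\sigma$ with $\sigma$
invertible and antidiagonal. Let $\Xi$ be the finite set of matrices which
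occur as $g$ varies. This proves~(1).

Finally, take $g=1$. Then $W$ is non-zero and periodic, while $W_+$ is bounded
above. So $W_-\ne0$. As $W_-$ is bounded below, we have
$U'\cong W_-/\tau^{-1}W_-\ne0$, which proves~(2).
\end{proof}

\section{Points of the nucleus}\label{se:inside}

We return to the group $G$, and fix $\fp\in\Theta_G$.

\begin{theorem}\label{th:line}
There are a finite set $\Xi\subseteq GL_2(k)$ and pencils $Q$ and $X$ of period
zero in $\stmod(kG)$ with the following properties. The modules $X_0$ and
$X_1$ lie in the principal block and are supported in the closure of $\fp$.
The pencil $X_\fp$ is $\Xi$-good for $Q$, and $\langle Q,X_\fp\rangle\ne0$.
\end{theorem}
\begin{proof}
Choose a homogeneous element of $H^*(G,k)$ outside $\fp$, of degree $d>0$.
Apply Theorem~\ref{th:pencils} to the group $H$ of Definition~\ref{def:H}, to
obtain $\Xi$ and pencils $Q'$ and $X'$ of period $n$. There is an element
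$\zeta\in H^n(G,k)$ outside $\fp$, and we take $\zeta=1$ if $n=0$.

A bracket is computed by applying Hom functors to a triangle. So it is
preserved by the natural isomorphisms of Lemma~\ref{le:Hom}. For $g\in N$, the
system $\langle Q',{}^gX'\rangle$ formed in $\DD(kL)$ is therefore isomorphic
to $\langle Q',{}^gX'\otimes C^*BE\rangle$ formed in $\DD(kH)$. By
Lemma~\ref{le:good}, it is filtered by the $\Delta_\sigma$ with $\sigma\in\Xi$.
Even degree elements of $H^*(G,k)$ act as endomorphisms of this system, so its
localisation at $\fp$ is a colimit of copies of it. By Lemmas~\ref{le:wide}
and~\ref{le:Hom}, $(\Phi X')_\fp$ is $\Xi$-good for $\Phi Q'$, and the system
is non-zero.

Set $Q=\Phi Q'$ and $X=(b\,\Phi X')\kos\fp$. By Lemma~\ref{le:block}, we have
$X_\fp\cong(\Phi X')_\fp\otimes(k\kos\fp)$. This is $\Xi$-good for $Q$ by
Lemma~\ref{le:good}. The system is still non-zero, by Nakayama's lemma and
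the finite generation in Lemma~\ref{le:Hom}.

If $n>0$, it remains to change the period. Replace $q_1$ and $x_1$ by
$q_1\zeta$ and $x_1\zeta$. The new brackets are $\zeta^{i+j}\beta_{ij}$, and they
have degree zero. Since $\zeta$ acts invertibly, the part of the new system in
any $n$ consecutive degrees is isomorphic to the cokernel of $\zeta-1$ on the
old system. So the new system is a direct sum of copies of this cokernel, and
Lemma~\ref{le:wide} finishes the proof.
\end{proof}

With these pencils, we associate to a Kronecker module $M$ the $kG$-module
\[ X(M)=\cone\bigl(x_0\otimes m_0+x_1\otimes m_1\colon
X_0\otimes M_0\to X_1\otimes M_1\bigr). \]
It lies in the principal block, and is supported in the closure of $\fp$. In
the other direction, we associate to a $kG$-module $Y$ the Kronecker module
\[ h(Y)=\bigl(q_0^*,q_1^*\colon\sHom^*(Q_1,Y_\fp)\to\sHom^*(Q_0,Y_\fp)\bigr). \]
The functor $h$ satisfies the hypotheses of Corollary~\ref{co:wide}.

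\begin{corollary}\label{co:line}
If $M\ne0$, then $h(X(M))$ is non-zero, and is filtered by the modules
${}^\sigma M$ with $\sigma\in\Xi$.
\end{corollary}
\begin{proof}
Let $\beta_{ij}\colon U\to U'$ be the system $\langle Q,X_\fp\rangle$. The maps
of $h(X(M))$ are the brackets of $q_0$ and $q_1$ with the localisation of
$\sum_jx_j\otimes m_j$. By linearity, \eqref{eq:natural} and compatibility with
direct sums, they are
\[ \sum_j\beta_{ij}\otimes m_j\colon U\otimes M_0\to U'\otimes M_1
\qquad(i=0,1). \]
As a functor of the system, this is exact, preserves unions, and takes
$\Delta_\sigma$ to ${}^\sigma M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:thick}]
For $\lambda=[\lambda_0:\lambda_1]\in\bP^1(k)$, let $M_\lambda$ be the Kronecker
module $\lambda_0,\lambda_1\colon k\to k$. Any set of these is rigid, and
${}^\sigma M_\lambda\cong M_{\sigma\lambda}$. The module
$Y_\lambda=X(M_\lambda)$ is finite dimensional. Its support is the closure of
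$\fp$, since $h(Y_\lambda)\ne0$.

Choose $I\subseteq\bP^1(k)$ maximal such that the finite sets $\Xi\lambda$,
$\lambda\in I$, are pairwise disjoint. Each point excludes only finitely many
others, so $|I|=|k|$. Fix $\lambda\in I$. By Corollary~\ref{co:wide}, the
modules $Y$ such that $h(Y)$ is filtered by the $M_\mu$ with
$\mu\notin\Xi\lambda$ form a localising subcategory. It contains $Y_{\lambda'}$
for every other $\lambda'\in I$, and every $Y$ with $Y_\fp=0$. It does not
contain $Y_\lambda$. Indeed, $h(Y_\lambda)$ has a submodule $M_{\sigma\lambda}$
with $\sigma\in\Xi$, and this has no non-zero map to any module filtered by
those $M_\mu$. This proves the first statement.

Now take a non-empty closed subset of $\Theta_G$, with minimal primes
$\fp=\fp_1,\fp_2,\dots,\fp_r$. For each non-empty $J\subseteq I$, consider the
thick subcategory generated by the $Y_\lambda$ with $\lambda\in J$, together
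with $k\kos\fp_2,\dots,k\kos\fp_r$. These subcategories all have the given
support, and they are distinct by the first statement. This gives $2^{|k|}$ of
them. There are no more, because there are at most $|k|$ isomorphism classes
of finite dimensional modules.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:localising}\,(2)]
For a localising subcategory $\cL$ on which $h$ is non-zero, let $c(\cL)$ be
the least dimension of a non-zero $h(Y)$ with $Y\in\cL$. Given an infinite
cardinal $\kappa$, choose $M$ as in Proposition~\ref{pr:large}, and let
$\cL=\Loc(X(M)_\fp)$. This lies in the principal block part of $\cT(\fp)$. By
Corollaries~\ref{co:line} and~\ref{co:wide}, $h$ is non-zero on $\cL$, and all
its values there are filtered by twists of $M$. So $c(\cL)\ge\kappa$. Since the
cardinals $c(\cL)$ are unbounded, these subcategories cannot be indexed by a
set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:global}]
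Condition (1) says that $\Theta_G=\varnothing$. It implies (2) and (4) by
Proposition~\ref{pr:distributive}. It implies (3) by
Theorem~\ref{th:localising}\,(1), since $\cC\mapsto\Loc(\cC)$ is injective.

If (1) fails, then $\Theta_G$ contains a closed point $\fp$. So (2) fails by
Theorem~\ref{th:localising}\,(2), and (3) fails by Theorem~\ref{th:thick}. For
(4), we adapt an argument used for perfect complexes in~\cite{GS}. Let
$\cC=\Thick(Y_\lambda)$ and $\cC_i=\Thick(X_i)$, so that
$\cC\subseteq\cC_0\vee\cC_1$. If $Y\in\cC\cap\cC_i$, then $h(Y)$ is filtered by
modules $M_\mu$. But one of its two vector spaces is zero, because
$Q_i\perp Y_\fp$. Hence $h(Y)=0$. Thus $h$ vanishes on
$(\cC\cap\cC_0)\vee(\cC\cap\cC_1)$, while it does not vanish on
$\cC\cap(\cC_0\vee\cC_1)=\cC$.
\end{proof}

\begin{remark}
The conditions of Theorem~\ref{th:global} fail for the symmetric group of
degree $n$ when $p$ is odd and $n\ge2p$, or $p=2$ and $n\ge6$. They fail for
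the groups $\bZ/3^r\times\Sigma_3$ with $p=3$ and $\bZ/2\times A_4$ with $p=2$,
although Benson and Carlson~\cite{BC} proved the weaker conjectures
of~\cite{BG} for these. They also fail for $SL(2,3)$ with $p=2$. In that case
$kG$ has tame representation type and $V_G$ is a single point, so
$\StMod(kG)$ has just two localising tensor ideals, but a proper class of
localising subcategories.
\end{remark}

\end{document}
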